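\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bH}{\mathbf H}
\newcommand{\bR}{\mathbf R}
\newcommand{\bX}{\mathbf X}
\newcommand{\bI}{\mathbf I}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bi}{\mathbf i}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf The rate of convergence in total variation of eigenvectors of sample covariance and Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that any fixed number of eigenvectors of a sample covariance matrix $\frac1n\bX\bX^T$, taken with all their coordinates, lie within total variation distance $O(n^{-1/2+\eps})$ of a Haar distributed frame. The entries of the $p\times n$ matrix $\bX$ are i.i.d., standardized and subgaussian, and their law dominates a multiple of Lebesgue measure on some interval. The bound is uniform over the spectrum and over $\theta\le p/n\le1$, the hard edge included. It holds jointly with the corresponding singular values and right singular vectors, and in this form the exponent $1/2$ is optimal. The same result is obtained for Wigner matrices.
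\end{abstract}

\section{Introduction}

Let $\xi$ be a real random variable such that, for some $c>0$ and some nonempty bounded open interval $J$,
\begin{gather}
\E\xi=0,\qquad \E\xi^2=1,\qquad \E e^{c\xi^2}<\infty,\label{mom}\\
\Pr\{\xi\in A\}\ge c\,|A\cap J|\quad\text{for all Borel sets }A.\label{doe}
\end{gather}
Doeblin's condition \eqref{doe} allows atoms. It holds whenever the law of $\xi$ has a nonzero component with a piecewise continuous density. Let $\bX$ be a $p\times n$ matrix of independent copies of $\xi$, and put $y=p/n\le1$. Write
$$
n^{-1/2}\bX=\sum_{k=1}^p\lambda_k\bu_k\bv_k^T,\qquad \lambda_1\ge\dots\ge\lambda_p\ge0,
$$
for a singular value decomposition, in which each pair $(\bu_k,\bv_k)$ is multiplied by an independent random sign. The $\bu_k$ are the eigenvectors of $\frac1n\bX\bX^T$. For $K\subset\{1,\dots,p\}$ we study the distance
$$
\Delta_n(K):=d_{TV}\Big((\lambda_k,\bu_k,\bv_k)_{k\in K},\ (\lambda_k,\bu_k^\circ,\bv_k^\circ)_{k\in K}\Big).
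$$
Here $(\bu_k^\circ)$ and $(\bv_k^\circ)$ are Haar distributed orthonormal systems in $\mathbb R^p$ and $\mathbb R^n$, independent of each other and of $\bX$. For Gaussian $\xi$ the distance is zero. For discrete $\xi$ it equals one, so some regularity assumption is needed.

The problem of the sense in which non-Gaussian eigenvectors are asymptotically Haar distributed goes back to Silverstein \cite{S81}; see \cite[Chapter 10]{BS} and the survey \cite{OVW}. The full matrix of eigenvectors remembers the fourth moment of $\xi$ \cite{S84}. An individual eigenvector is nevertheless expected to behave like a uniform point of the sphere, and this has been confirmed for particular statistics.

Knowles and Yin \cite{KY} and Tao and Vu \cite{TV} proved comparison theorems for eigenvector coordinates, which in the bulk require four matching moments. Bourgade and Yau \cite{BY} proved asymptotic normality of a fixed projection without moment matching. Marcinek and Yau \cite{MY} extended this to finitely many projections of finitely many eigenvectors; for covariance matrices see also \cite{BKYY}. Gaussian fluctuations of quadratic forms were obtained in \cite{CES,BL2}, and optimal bounds for the largest coordinate in \cite{BL1}. These results do not need \eqref{doe}. As far as we know, however, it has remained open whether the law of a whole eigenvector approaches the uniform law, that is, whether \emph{no} test can tell them apart. We show that it does, and we find the exponent of the rate.

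Throughout, $C$ and $c$ denote positive constants which may depend on the law of $\xi$ and on fixed parameters such as $\theta,d,\eps$, but not on $n$, $p$ or $K$. We prove the following results.

\begin{thm}\label{t1}
Assume \eqref{mom} and \eqref{doe}. Let $\theta,\eps>0$ and $d\ge1$. Then, for $\theta\le y\le1$ and every set $K$ of $d$ indices,
$$
\Delta_n(K)\le Cn^{-\frac12+\eps}.
$$
\end{thm}

Now let $\bX$ be a symmetric matrix of order $p=n$ whose entries on and above the diagonal are independent copies of $\xi$. Let $\lambda_1\ge\dots\ge\lambda_n$ and $\bu_k$ be the eigenvalues and the randomly signed unit eigenvectors of $n^{-1/2}\bX$. Define $\Delta_n(K)$ as before, omitting $\bv_k$ and $\bv_k^\circ$.

\begin{thm}\label{t2}
Under \eqref{mom} and \eqref{doe}, the bound of Theorem \ref{t1} holds for this Wigner matrix and every set $K$ of $d$ indices.
\end{thm}

\begin{thm}\label{t3}
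Assume \eqref{mom} and $\E\xi^3\ne0$. For Wigner matrices, and for sample covariance matrices with $\theta\le y\le1-\theta$, we have, for every $\eps>0$ and all large $n$,
$$
\frac1p\sum_{k=1}^p\Delta_n(\{k\})\ge n^{-\frac12-\eps}.
$$
\end{thm}

Thus every distributional limit theorem for a uniform point of the sphere holds for each $\bu_k$. For instance, the signs of the $p$ coordinates are within $Cn^{-1/2+\eps}$ of $p$ fair coin tosses in total variation. Also, uniformly in $k$,
\begin{align*}
\Pr\{p\max_a u_k(a)^2\le2\log p-\log\log p-\log\pi+2x\}&\to\exp(-e^{-x}),\\
\Pr\{p^{3/2}\min_a|u_k(a)|>x\}&\to\exp(-x\sqrt{2/\pi}),\quad x\ge0.
\end{align*}

In the covariance case we follow G\"otze and Tikhomirov \cite{GT}, who replaced $\bX\bX^T$ by a symmetric block matrix $\bH$ in order to remove the singularity at the hard edge. The resolvent of $\bH$ stays bounded uniformly in $y$. Like a Wigner matrix, $\bH$ is linear in the entries, so that any function of a few eigenpairs has a gradient of small rank. A derivative in one entry can therefore be replaced by a derivative along a short, delocalized vector field. Integration by parts then removes it with a gain of almost $n^{-1/2}$, even if the function oscillates rapidly. We apply this to infinitesimal rotations of $\bH$.

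Several tools are borrowed. Integration by parts under \eqref{doe} follows Bally and Caramellino \cite{BC}. The operator \eqref{P} and the expansion \eqref{neu} are modelled on matrix completion \cite{CR}. Infinitesimal rotations are familiar from Stein's method \cite{CM}, and Section 5 uses Lindeberg's replacement of entries.

\section{Inequalities for the variation distance via the heat semigroup}

We treat the covariance case (C) and the Wigner case (W) together, and assume that $n$ is large. In case (C) put
$$
N=p+n,\qquad G=SO(p)\times SO(n),\qquad \bw_k=(\bu_k,\bv_k)/\sqrt2.
$$
In case (W) put $N=p=n$, $y=1$, $G=SO(n)$ and $\bw_k=\bu_k$.

Let $\mathcal M$ be the set of all tuples $(\bw_k\bw_k^T)_{k\in K}$ which arise in this way from orthonormal systems. The group $G$ acts transitively on $\mathcal M$ by conjugation. We equip $\cS=\mathbb R^d\times\mathcal M$ with the product $ds$ of Lebesgue measure and the invariant probability measure. A bar denotes the average over $G$ of a function or a measure on $\cS$.

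Let $L_{ab}$ be the vector field on $\cS$ generated by $\Omega_{ab}=\mathbf e_a\mathbf e_b^T-\mathbf e_b\mathbf e_a^T$, where $a<b$ belong to the same factor of $G$. Put $|\nabla q|^2=\sum(L_{ab}q)^2$. A \emph{generator} is one of the $L_{ab}$ or one of the $d$ partial derivatives on $\mathbb R^d$. Let $T_t=\exp(t\sum L^2)$, with the sum over all generators, and let $\Gamma_t(s',s)$ be its smooth positive kernel. The operator $T_t$ commutes with the generators, with $G$, and with conjugation by diagonal sign matrices.

\begin{lem}\label{heat}
For bounded $\varphi$, generators $L_1,\dots,L_r$ and smooth integrable $q$,
\begin{align}
\|L_1\cdots L_rT_t\varphi\|_\infty&\le(r/t)^{r/2}\|\varphi\|_\infty,\label{h1}\\
\int|q-\bar q|\,ds&\le Cn^{-1/2}\int|\nabla q|\,ds.\label{h2}
\end{align}
\end{lem}

\begin{proof}
On a complete manifold with Ricci curvature at least $\varkappa\ge0$, the heat semigroup satisfies
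$$
|\operatorname{grad}T_t\varphi|^2\le\frac{\varkappa}{e^{2\varkappa t}-1}\|\varphi\|_\infty^2,
$$
where the fraction means $1/(2t)$ if $\varkappa=0$; see \cite[Theorem 4.7.2]{BGL}. We lift functions to $\mathbb R^d\times G$ and apply this $r$ times, with $\varkappa=0$ and time $t/r$. This gives \eqref{h1}.

For \eqref{h2} we follow Ledoux \cite{L}. If the $\Omega_{ab}$ are orthonormal, $SO(p)$ has Ricci curvature $(p-2)/2$. So for the heat semigroup $T^G_t$ of $G$ we may take $\varkappa=(p-2)/2$. For $|\varphi|\le1$ we get
$$
\int\varphi(q-\bar q)\,ds=\int_0^\infty\!\!\int\nabla T_t^G\varphi\cdot\nabla q\,ds\,dt\le C\varkappa^{-1/2}\int|\nabla q|\,ds.\qedhere
$$
\end{proof}

\begin{cor}\label{smooth}
Let $\mu,\nu,\nu'$ be finite measures on $\cS$. Suppose that $|\int L\varphi\,d\nu'|\le A\|\varphi\|_\infty$ for every generator $L$ and every smooth $\varphi$ which is bounded together with its derivatives. Let $q$ be the density of $\nu T_t$. Then, in variation norm,
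$$
\|\mu-\bar\mu\|\le2\|\mu-\nu\|+4\|\nu-\nu'\|+CAn^2\sqrt t+Cn^{-1/2}\int|\nabla q|\,ds.
$$
\end{cor}

\begin{proof}
Since $T_t\varphi-\varphi=\int_0^t\sum L(LT_r\varphi)\,dr$, inequality \eqref{h1} gives $\|\nu'T_t-\nu'\|\le CAn^2\sqrt t$. Both $T_t$ and averaging over $G$ are contractions. It remains to use \eqref{h2}.
\end{proof}

\section{Bounds for the symmetrized matrix}

In cases (C) and (W) respectively, put
$$
\bH=\frac1{\sqrt n}\begin{pmatrix}\mathbf O&\bX\\ \bX^T&\mathbf O\end{pmatrix},
\qquad \bH=\frac1{\sqrt n}\bX .
$$
Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $\bH$. This agrees with the earlier notation, and $\bH\bw_k=\lambda_k\bw_k$ for $k\le p$. Put
$$
S=S(\bH)=(\lambda_k,\bw_k\bw_k^T)_{k\in K}\in\cS.
$$
If $\mu$ is the law of $S$, then $\Delta_n(K)=\frac12\|\mu-\bar\mu\|$.

Let $\cE$ be the set of unordered pairs $e=\{a,b\}$ which carry a random entry, the diagonal included in case (W). Write $\bH=n^{-1/2}\sum_{e\in\cE}x_e\mathbf B_e$, where $\mathbf B_e$ has ones at $(a,b)$ and $(b,a)$ and zeros elsewhere. We put $\partial_e=\partial/\partial x_e$ and use multi-indices $\alpha$ on $\cE$.

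By \eqref{doe} there is a pair $(\xi,\zeta)$ with $\zeta\in\{0,1\}$ and $\Pr\{\zeta=1\}>0$ such that, given $\zeta=1$, the variable $\xi$ is uniform on $J$. An \emph{ensemble} is a law of independent pairs $(x_e,\zeta_e)$, $e\in\cE$, each of which is of one of three kinds:
\begin{itemize}
\item a copy of $(\xi,\zeta)$;
\item \emph{reflected}, that is, a copy of $(-\xi,-\zeta)$;
\item \emph{frozen}, that is, a constant in $[-\log n,\log n]\times\{0,\pm1\}$.
\end{itemize}
In the original ensemble all pairs are of the first kind. The number of frozen entries is always bounded by a constant, and all estimates are uniform over ensembles with a given bound. An event holds \emph{with overwhelming probability} if its complement has probability $O(n^{-D})$ for every $D$.

Let $\eta=n^{-1+\delta}$, where $0<\delta<1/100$ will be chosen in the proof of Lemma \ref{main}. Exponents denoted by $B,B_0,B_1$ depend only on $d$, and in particular not on $\delta$. Put $\bR(z)=(\bH-z\bI)^{-1}$. A superscript $(j)$ indicates that the $j$th row and column of $\bH$ are deleted, and $\mathbf x_j$ is the $j$th column of $\sqrt n\,\bH$ without its $j$th entry.

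\begin{lem}\label{res}
Fix $C_1$. In every ensemble, with overwhelming probability, $\max_j|R_{jj}(z)|\le C$ for all $z=u+iv$ such that
$$
|u|\le C_1,\qquad \eta\le v\le1,\qquad 1-y\le C_1|z|.
$$
The same holds for the resolvents $\bR^{(j)}$, $j\le p$.
\end{lem}

\begin{proof}
We combine the equations of \cite{GT} with an induction on scales as in \cite{BK}. Put $\Lambda=\max_j|R_{jj}|$. In case (C) let
$$
m_1=\frac1n\sum_{j\le p}R_{jj},\qquad m_2=\frac1n\sum_{j>p}R_{jj}=m_1-\frac{1-y}z .
$$
In case (W) let $m_1=m_2=\frac1n\Tr\bR$. By Schur's formula, for $j\le p$,
\begin{equation}\label{schur}
R_{jj}(z+m_2)=-1+\eps_jR_{jj},\qquad \eps_j=H_{jj}+m_2-\tfrac1n\mathbf x_j^T\bR^{(j)}\mathbf x_j .
\end{equation}
For $j>p$ the same holds with $m_1$ in place of $m_2$.

Deleting a row and column changes $\Tr\bR$ by at most $1/v$. By the relation between $m_1$ and $m_2$, it changes each block trace by at most $C/v$. By the Hanson--Wright inequality \cite{RV13}, with overwhelming probability $\mathbf x_j^T\bR^{(j)}\mathbf x_j$ differs from the corresponding block trace by at most $C\log^2n\,\|\bR^{(j)}\|_{HS}$. The terms which contain frozen entries obey the same bound. Since $\|\bR^{(j)}\|_{HS}^2=v^{-1}\im\Tr\bR^{(j)}$, we obtain
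$$
\max_j|\eps_j|\le C\log^2n\,\sqrt{(1+\Lambda)/(nv)} .
$$
A union bound over a polynomially fine net makes this simultaneous in $z$.

Suppose that $\Lambda(z)\le2C_2$ for a constant $C_2$. Then $\eps_jR_{jj}=o(1)$, and summing \eqref{schur} gives
$$
m_1\Big(z-\frac{1-y}z+m_1\Big)=-y+o(1),\qquad m_2(z+m_1)=-1+o(1).
$$
Hence $|m_1|,|m_2|\le C_3$, where $C_3\ge1$ depends only on $C_1$. It follows that $|z+m_1|$ and $|z+m_2|$ are at least $y/(2C_3)$. Now \eqref{schur} yields $\Lambda(z)\le C_2$, provided that we take $C_2=4C_3/\theta$.

Finally, $\Lambda\le1$ for $v=1$, and
\begin{equation}\label{ward}
|\partial R_{ab}/\partial v|\le v^{-1}(\im R_{aa}\,\im R_{bb})^{1/2}.
\end{equation}
Thus $v\Lambda(u+iv)$ is nondecreasing in $v$, and the claim follows by halving $v$ repeatedly. The proof for $\bR^{(j)}$ is the same.
\end{proof}

Let $I=[c_0(1-y)-\eta,C_0]$ in case (C) and $I=[-C_0,C_0]$ in case (W), where $c_0\le1$ is a small and $C_0$ a large constant.

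\begin{lem}\label{gap}
In the original ensemble, with probability at least $1-C/n$, each $\lambda_k$ with $k\in K$ lies in $I$ and satisfies $\min_{l\ne k}|\lambda_l-\lambda_k|\ge n^{-4}$.
\end{lem}

\begin{proof}
Rudelson and Vershynin \cite[Theorem 1.1]{RV09} proved that, in case (C),
$$
\Pr\Big\{\lambda_p\le x\,\frac{n-p+1}{2n}\Big\}\le(Cx)^{n-p+1}+e^{-cn},\qquad x>0.
$$
Hence $\lambda_p\ge n^{-4}$ with probability $1-O(n^{-3})$. Also $\lambda_p\ge c_0(1-y)-\eta$ with overwhelming probability; this is trivial if $n-p\le n^\delta$. Together with the standard bound $\|\bH\|\le C_0$, this puts $\lambda_1,\dots,\lambda_p$ in $I$.

It remains to consider $\lambda_k-\lambda_{k+1}$ for a given $k<p$. We argue as Nguyen, Tao and Vu \cite{NTV}. There is $j\le p$ with $|w_k(j)|\ge(2p)^{-1/2}$. Let $\lambda'\in[\lambda_{k+1},\lambda_k]$ be the $k$th eigenvalue of $\bH^{(j)}$, with a unit eigenvector $\bw'$ chosen as a function of $\bH^{(j)}$. The eigenvalue equation gives
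$$
|w_k(j)|\,|\langle\mathbf x_j,\bw'\rangle|\le\sqrt n\,(\lambda_k-\lambda').
$$
So a gap smaller than $n^{-4}$ forces $|\langle\mathbf x_j,\bw'\rangle|\le2n^{-3}$.

Fix $j$ and condition on $\bH^{(j)}$. By Lemma \ref{res} at $\lambda'+i\eta$, we may assume that $\|\bw'\|_\infty^2\le C\eta$. At least half of the squared norm of $\bw'$ is carried by the indices $a$ with $\{j,a\}\in\cE$; in case (C) this holds because $\lambda'>0$. Therefore at least $c/\eta$ of these indices satisfy $|w'(a)|\ge1/(2\sqrt n)$. With overwhelming probability one of them has $\zeta_{\{j,a\}}=1$. Given this, $\langle\mathbf x_j,\bw'\rangle$ has a density bounded by $C\sqrt n$. Summing over $j$, we get the probability $O(n^{-3/2})$.
\end{proof}

We now localize the eigenvalues. Fix a smooth $\psi:\mathbb R\to[0,1]$ which equals $1$ on $[-\frac12,\frac12]$ and $0$ outside $(-1,1)$. Fix also a smooth $\phi\ge0$, supported in $(-1,1)$, with $\sum_{i\in\mathbb Z}\phi(\cdot-i)=1$. Let $\bi=(i_k)_{k\in K}$ run over the integer tuples with $\operatorname{dist}(i_k\eta,I)\le\eta$. There are at most $n^d$ of them. Put
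$$
\chi_\bi(\bH)=\prod_{k\in K}\phi\Big(\frac{\lambda_k}\eta-i_k\Big)\,
\psi\Big(\sum_{l\ne k}\psi\big(n^4(\lambda_l-\lambda_k)\big)\Big),\qquad \chi=\sum_\bi\chi_\bi .
$$
Then $0\le\chi\le1$, and $\E(1-\chi)\le C/n$ by Lemma \ref{gap}. On the support of $\chi$, each $\lambda_k$ with $k\in K$ is at distance at least $n^{-4}/2$ from the other eigenvalues. The inner sum equals $\Tr\psi(n^4(\bH-\lambda_k\bI))-1$. By perturbation theory $\chi_\bi$ is therefore smooth, and on its support the derivatives of orders $1$ to $10$ of $\chi_\bi$, $\lambda_k$ and $\pm\bw_k$ are $O(n^B)$.

For each $\bi$ choose an even smooth function $h$ with $|h^{(r)}|\le C_r\eta^{-r}$. We require that $h=1$ within distance $2\eta$ of the points $\pm i_k\eta$, and that $h=0$ at distance more than $3\eta$ from all of them. Put $\Pi=\Pi_\bi=h(\bH)$.

\begin{lem}\label{pi}
We always have $|\partial^\alpha\Pi_{ab}|\le C_\alpha n^{|\alpha|}$. In every ensemble, with overwhelming probability,
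$$
|\partial^\alpha\Pi_{ab}|\le C_\alpha\,\eta\,(\log n)^{|\alpha|+1}n^{-|\alpha|/2}.
$$
\end{lem}

\begin{proof}
Let $r=|\alpha|+1$ and $\tilde h(u+iv)=\psi(v/\eta)\sum_{l\le r}h^{(l)}(u)(iv)^l/l!$. The Helffer--Sj\"ostrand formula states that $\Pi=\pi^{-1}\int\bar\partial\tilde h(z)\bR(z)\,du\,dv$. Here $|\bar\partial\tilde h|\le C\eta^{-1}|v/\eta|^r$, and the domain of integration has area $O(\eta^2)$.

The derivative $\partial^\alpha R_{ab}$ is $n^{-|\alpha|/2}$ times a signed sum of boundedly many products of $r$ resolvent entries. Each entry is at most $1/|v|$, which gives the first claim. For $u$ in the support of $h$ and $v\ge\eta$ we have $1-y\le C|z|$. So Lemma \ref{res} and integration of \eqref{ward} bound each entry by $C\eta|v|^{-1}\log n$ for $|v|\le\eta$. This gives the second claim.
\end{proof}

\section{The main Lemma}

Choose $\tau\in C_c^\infty(J)$ with $\E\,\zeta\tau(\xi)=1$, and put
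$$
\tau_e=\zeta_e^2\,\tau(\zeta_ex_e),\qquad \tau_e'=\partial_e\tau_e,\qquad \sigma_e=1-\tau_e .
$$
Derivatives are taken with $(\zeta_e)$ fixed. Unless $e$ is frozen with $\zeta_e\ne0$, we have
\begin{equation}\label{ibp}
\E\,\partial_e(\tau_eF)=0
\end{equation}
for smooth $F$ with derivatives of polynomial growth. The variables $\sigma_e$, $\tau_e'$ and $\tau_e\tau_e'$ are centered whenever $e$ is not frozen.

Fix $\bi$. In case (C) the matrix $\Pi$ is block diagonal, because $h$ is even. So in both cases we can define an $\cE\times\cE$ matrix $P$ by
\begin{equation}\label{P}
\Pi\mathbf B_e+\mathbf B_e\Pi-\Pi\mathbf B_e\Pi=\sum_{f\in\cE}P_{fe}\mathbf B_f .
\end{equation}
Let $\boldsymbol\tau$ and $\boldsymbol\sigma$ be the diagonal matrices with entries $\tau_e$ and $\sigma_e$. Put $Y_l=(P\boldsymbol\sigma)^lP$, and let $DF$ be the row vector $(\partial_eF)_{e\in\cE}$.

\begin{lem}\label{rank}
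Let $\varphi$ be smooth on $\cS$. For every $M\ge1$ the function $F=\chi_\bi\,\varphi(S)$ satisfies
\begin{equation}\label{neu}
DF=DF\,\boldsymbol\tau\,(Y_0+\dots+Y_{M-1})+DF\,Y_M .
\end{equation}
The function $\varphi(S)$ satisfies \eqref{neu} on the support of $\chi_\bi$.
\end{lem}

\begin{proof}
Let $\bH$ lie in the support of $\chi_\bi$. The matrix $(\bI-\Pi)\mathbf B_e(\bI-\Pi)$ annihilates every eigenvector whose eigenvalue is within $\eta$ of some $\lambda_k$, $k\in K$. Adding a small multiple of it to $\bH$ therefore changes neither $S$ nor $\chi_\bi$. Hence $DF=DF\,P$. It follows that $DF\,Y_l=DF\,\boldsymbol\tau Y_l+DF\,Y_{l+1}$, and we iterate.
\end{proof}

The weights which arise from \eqref{ibp} and \eqref{neu} are polynomials in the $\Pi_{ab}$, the $\tau_e$ and their derivatives. They have bounded degree and polynomially bounded coefficients. Let $\langle\alpha\rangle$ be the number of \emph{distinct} entries in $\alpha$. For a family $\Theta$ of such polynomials and $A\ge n^{-C}$, we write $\Theta\in\cC(A)$ if
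$$
\|\partial^\alpha\Theta\|_{L^r}\le A\,n^{-\langle\alpha\rangle/2+o(1)}
$$
for every fixed $r$ and $|\alpha|$. The bound is to be uniform over ensembles, over $\bi$ and over all other indices. By the Leibniz rule and H\"older's inequality, $\cC(A)\cC(A')\subset\cC(AA')$.

Put $\kappa_{fe}=n^{-1}$ if $f\cap e\ne\emptyset$, and $\kappa_{fe}=n^{-2}$ otherwise. Then $\sum_f\kappa_{fe}\le C$. By Lemma \ref{pi}, for every fixed $|\beta|$,
\begin{equation}\label{Pclass}
\partial^\beta P_{fe}\in\cC(n^{2\delta-|\beta|/2}\kappa_{fe}).
\end{equation}

\begin{lem}\label{sum}
Let $\Theta_e\in\cC(a_e)$ for $e\in\cE$, and put $A=\sqrt n\,\|a\|_\infty+n^{-1/2}\|a\|_1$. Let $(\gamma_e)$ be one of the families $(\sigma_e)$, $(\tau_e')$, $(\tau_e\tau_e')$. Then
$$
\sum_e\gamma_e\Theta_e\in\cC(A),\qquad \sum_e\partial_e(\tau_e\Theta_e)\in\cC(A).
$$
\end{lem}

\begin{proof}
Apply $\partial^\alpha$ to the first sum. There are boundedly many $e$ which are frozen or occur in $\alpha$. Each contributes at most $a_en^{-(\langle\alpha\rangle-1)/2+o(1)}$ in $L^r$, which is admissible.

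For the remaining sum and even $r$, expand the $r$th moment into the terms
$$
\E\,\gamma_{e_1}\cdots\gamma_{e_r}\Psi,\qquad \Psi=\prod_{i=1}^r\partial^\alpha\Theta_{e_i}.
$$
Fix a point $x_*$ outside the closure of $J\cup(-J)$. When $x_e=x_*$, the function $\Psi$ does not depend on $\zeta_e$. If $e$ occurs exactly once among $e_1,\dots,e_r$, then, since $\gamma_e$ is centered, we may replace $\Psi$ by
$$
\Psi-\Psi|_{x_e=x_*}=\int_{x_*}^{x_e}\partial_e\Psi\,dx .
$$
We do this for all such $e$; suppose there are $l$ of them. Values $|x_e|>\log n$ contribute $O(n^{-D})$ for every $D$. For the other values, the integrand is evaluated in an ensemble with $l$ more frozen entries, and it carries $l$ new distinct derivatives. So the term is at most
$$
a_{e_1}\cdots a_{e_r}\,n^{-r\langle\alpha\rangle/2-l/2+o(1)}.
$$
Now sum over the indices. An index which occurs once gives the factor $n^{-1/2}\|a\|_1\le A$. An index which occurs $b\ge2$ times gives at most $\|a\|_2^b\le A^b$, because $\|a\|_2^2\le\|a\|_\infty\|a\|_1$. This proves the first claim.

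For the second it remains to consider $\partial^\alpha\sum_e\tau_e\partial_e\Theta_e$. The term with index $e$ has norm at most $a_en^{-\langle\alpha\rangle/2+o(1)}$, with a further factor $n^{-1/2}$ if $e$ does not occur in $\alpha$. The triangle inequality suffices.
\end{proof}

\begin{lem}\label{chain}
Fix $l\ge0$. Let $Q^0,\dots,Q^l$ be matrices with $Q^i_{fe}\in\cC(\kappa_{fe})$, and put $Y=Q^l\boldsymbol\sigma Q^{l-1}\cdots\boldsymbol\sigma Q^0$. Then, for $\Theta\in\cC(A)$,
$$
Y_{fe}\in\cC(n^{-1-l/2}),\qquad \sum_f\partial_f(\tau_f\Theta Y_{fe})\in\cC(An^{-1/2}).
$$
\end{lem}

\begin{proof}
By Lemma \ref{sum}, the matrix $Q^i\boldsymbol\sigma$ maps vectors with entries in $\cC(A')$ to vectors with entries in $\cC(A'n^{-1/2})$. This gives the first claim. If $l\ne1$, then $Y_{fe}\in\cC(\kappa_{fe})$, and the second claim follows from Lemma \ref{sum}. If $l=1$, the sum equals
$$
\sum_g\sigma_g\sum_f\partial_f\big(\tau_f\Theta Q^1_{fg}Q^0_{ge}\big)-\sum_g\tau_g\tau_g'\,\Theta Q^1_{gg}Q^0_{ge}.
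$$
The inner sum belongs to $\cC(An^{-1/2}\kappa_{ge})$, and so does $\Theta Q^1_{gg}Q^0_{ge}$. We apply Lemma \ref{sum} once more.
\end{proof}

Define a measure $\nu$ on $\cS$ by $\int\varphi\,d\nu=\E\,\chi\varphi(S)$ in the original ensemble. The following rough bound allows us to smooth $\nu$ on a polynomially small scale.

\begin{lem}\label{rough}
There is a measure $\nu'$ with $\|\nu-\nu'\|\le C/n$ which satisfies the hypothesis of Corollary \ref{smooth} with $A=Cn^{B_0}$.
\end{lem}

\begin{proof}
Put $\chi_\bi'=\chi_\bi\,\psi(4\|Y_{10}\|_{HS}^2)$, where $Y_{10}$ is formed from $\Pi_\bi$. Define $\nu'$ with the weight $\sum_\bi\chi_\bi'$ in place of $\chi$. The entries of $Y_{10}$ belong to $\cC(n^{22\delta-6})$. Hence the two weights coincide with overwhelming probability.

For each generator $L$ we have $(L\varphi)(S)=D(\varphi(S))\,V$, where the vector $V$ lists the entries of a symmetric matrix. For $L=L_{ab}$ this matrix is $\sqrt n\,[\Omega_{ab},\bH]$. For the derivative in $\lambda_k$ it is $\sqrt n\,\bu_k\bu_k^T$ in case (W), and the symmetrization of the block $\sqrt n\,\bu_k\bv_k^T$ in case (C).

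On the support of $\chi_\bi'$ we have $\|Y_{10}\|\le1/2$. There \eqref{neu} gives
$$
\chi_\bi'\,(L\varphi)(S)=D(\varphi(S))\,\boldsymbol\tau Z,\qquad
Z=\chi_\bi'\,(Y_0+\dots+Y_9)(\bI-Y_{10})^{-1}V .
$$
The entries of $Z$ and their first derivatives are at most $Cn^B$ times $1+\max_e|x_e|$. By \eqref{ibp},
$$
\E\,\chi_\bi'(L\varphi)(S)=-\E\,\varphi(S)\sum_e\partial_e(\tau_eZ_e).
$$
Summation over $\bi$ finishes the proof.
\end{proof}

From now on $t=n^{-2B_0-6}$. For $s\in\cS$ put
$$
F_{s,\bi}=\chi_\bi\,\Gamma_t(S,s),\qquad F_s=\sum_\bi F_{s,\bi}.
$$
For an ensemble $\omega$ put
$$
q_\omega(s)=\E_\omega F_s,\qquad q_\omega^\alpha(s)=\E_\omega\partial^\alpha F_s .
$$
For the original ensemble we write $q$. This is the density of $\nu T_t$.

If an orthonormal frame $\mathbf U$ has derivative $\mathbf U'$, then $\mathbf U'=\Omega\mathbf U$ with the skew-symmetric matrix $\Omega=\mathbf U'\mathbf U^T-\mathbf U\mathbf U'^T-\mathbf U\mathbf U^T\mathbf U'\mathbf U^T$. So on the support of $\chi$ the operator $\partial_e$ acts on functions of $S$ as a linear combination of generators. Its coefficients and their derivatives up to order $8$ are $O(n^B)$. By \eqref{h1} and duality,
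\begin{equation}\label{crude}
\sup_{\bH}\int|\partial^\alpha F_{s,\bi}|\,ds\le Cn^{B_1},\qquad|\alpha|\le9 .
\end{equation}
We can now state the main estimate. Fix $0<\eps<1/20$ and put $\rho=n^{-1/2+\eps}$.

\begin{lem}\label{main}
For a suitable $\delta=\delta(d,\eps)$ the following holds. Let $1\le|\alpha|\le9$, and let all entries which occur in $\alpha$ be frozen in $\omega$. Then
$$
\int\big(|q_\omega^\alpha|-\rho^{|\alpha|}q_\omega\big)_+\,ds\le Cn^{-100}.
$$
\end{lem}

\begin{proof}
Take an integer $M\ge2(B_1+d+120)$. Put $\delta=\eps/(8M)$ and $\rho_0=n^{-1/2+\eps/2}$. Since $F_s$ does not depend on $(\zeta_e)$, we may assume that $\zeta_e=0$ for all frozen $e$. Then \eqref{ibp} holds for every $e$, and derivatives in frozen entries do not act on $\boldsymbol\tau$ or $\boldsymbol\sigma$.

Fix $\bi$ and write $F=F_{s,\bi}$. We claim that, for $\Theta\in\cC(A)$,
\begin{equation}\label{ind}
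\E_\omega\Theta\,\partial^\alpha F=\E_\omega WF+\sum_{|\beta|\le|\alpha|}\E_\omega\Xi_\beta\,\partial^\beta F,
\end{equation}
where $W\in\cC(A\rho_0^{|\alpha|})$ and $\Xi_\beta\in\cC(An^{-M/2})$ do not depend on $s$.

This is clear for $\alpha=0$. Otherwise write $\partial^\alpha=\partial^{\alpha'}\partial_e$, substitute \eqref{neu} for $\partial_eF$, and distribute $\partial^{\alpha'}$ by the Leibniz rule. A derivative $\partial^\beta Y_l$ with $\beta\le\alpha'$ acts only on the factors $P$. By \eqref{Pclass} it equals $n^{2\delta(l+1)-|\beta|/2}$ times a sum of boundedly many matrices of the form treated in Lemma \ref{chain}. By the first claim of that Lemma, the terms which contain $Y_M$ can be put into the last sum in \eqref{ind}. For $l<M$, formula \eqref{ibp} gives
$$
\E_\omega\Theta\sum_f\tau_f(\partial^\beta Y_l)_{fe}\,\partial_f\partial^{\alpha'-\beta}F
=-\E_\omega\Theta'\,\partial^{\alpha'-\beta}F,
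$$
where
$$
\Theta'=\sum_f\partial_f\big(\tau_f\Theta(\partial^\beta Y_l)_{fe}\big)\in\cC(A\rho_0^{1+|\beta|})
$$
by the second claim. Induction on $|\alpha|$ proves \eqref{ind}.

Take $\Theta=1$. Since $F\ge0$,
$$
|\E_\omega WF|\le\rho^{|\alpha|}\E_\omega F+\E_\omega|W|\mathbf 1_{\{|W|>\rho^{|\alpha|}\}}F .
$$
We have $\int F\,ds\le1$. So, by Markov's inequality, the last term has integral $O(n^{-D})$ for every $D$. By \eqref{crude}, the last sum in \eqref{ind} has $L^1(ds)$ norm at most $n^{18+B_1-M/2+o(1)}$. It remains to sum over $\bi$.
\end{proof}

\section{Bounds for $\nabla q$}

For functions on $\cS$ write $f\preceq g$ if $\int(f-Cg)_+\,ds\le Cn^{-90}$. Each such relation below combines at most $Cn^3$ applications of Lemma \ref{main}, or averages of applications over frozen values. Taylor remainders are always taken in integral form. By \eqref{mom} and \eqref{crude}, values of an entry outside $[-\log n,\log n]$ contribute $O(n^{-D})$ in $L^1(ds)$ for every $D$, and we shall not mention them again.

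Let $\mathsf D_e$ denote the change of a quantity when the entry $e$ of the ensemble is reflected.

\begin{lem}\label{comp}
Let $\omega$ have at most $2N$ reflected entries and at most four frozen entries. Then $q_\omega\preceq q$.

Suppose in addition that at most two entries are frozen, that $\alpha$ involves only these, and that $0\le|\alpha|\le3$. Then, for distinct entries $e,f$ which are not frozen,
\begin{equation}\label{diff}
|\mathsf D_eq_\omega^\alpha|\preceq\rho^{|\alpha|+3}q,\qquad
|\mathsf D_e\mathsf D_fq_\omega^\alpha|\preceq\rho^{|\alpha|+6}q .
\end{equation}
\end{lem}

\begin{proof}
Take an ensemble $\omega'$, freeze one more entry $e$ at $x$, and let $g(x)$ be the corresponding density. By Lemma \ref{main}, $|g'|\le\rho g$ up to an error $O(n^{-100})$ in $L^1(ds)$. Gronwall's inequality compares any two values of $g$ on $[-\log n,\log n]$. Averaging one of them over the law of $x_e$, we get $g(x)\le2q_{\omega'}$, up to an error $O(n^{-99})$.

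The first two moments of $\xi$ and $-\xi$ agree. So Taylor's formula gives
\begin{equation}\label{tay}
\E g(-\xi)-\E g(\xi)=\int g'''(x)\,\mathfrak m(dx),
\end{equation}
where $\mathfrak m$ is a fixed finite signed measure with subgaussian tails. By Lemma \ref{main}, $|\mathsf D_eq_{\omega'}|\le C\rho^3q_{\omega'}$, again up to $O(n^{-99})$.

Now pass from the original ensemble to $\omega$, first reflecting and then freezing entries one at a time. Since $(1+C\rho^3)^{2N}\le2$, we get $q_\omega\preceq q$. To obtain \eqref{diff}, apply \eqref{tay} in one or two variables, then Lemma \ref{main}, and then the bound just proved.
\end{proof}

\begin{lem}\label{grad}
We have $\int|\nabla q|\,ds\le Cn^{6\eps}$.
\end{lem}

\begin{proof}
Fix a generator $L_{ab}$. By the invariance of $\Gamma_t$ and $\chi$, the function $-L_{ab}q$ is the expected derivative of $F_s$ in the direction $[\Omega_{ab},\bH]$. Thus
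\begin{equation}\label{rot}
-L_{ab}q=\sum_j\E\,(x_{bj}\partial_{aj}-x_{aj}\partial_{bj})F_s+q_0,
\end{equation}
where the sum is over $j\ne a,b$ with $\{a,j\}\in\cE$. In case (C) we have $q_0=0$. In case (W),
$$
q_0=\E\big(2x_{ab}(\partial_{aa}-\partial_{bb})+(x_{bb}-x_{aa})\partial_{ab}\big)F_s .
$$
Each term here has the form $\E\,x_e\partial_fF_s$ with $e\ne f$. Since $x_e$ is centered, it is an integral of second derivatives with $e$ and $f$ frozen. Hence $|q_0|\preceq\rho^2q$.

Let $\omega_j$ be the original ensemble with $x_{aj}$ and $x_{bj}$ frozen at zero. In the $j$th term of \eqref{rot}, expand $\partial_{aj}F_s$ and $\partial_{bj}F_s$ to second order in these two entries. The contributions of $\partial_{aj}\partial_{bj}F_s$ cancel. What remains is
$$
\varrho_j(s)=\tfrac12\,\E\xi^3\cdot\E_{\omega_j}\big(\partial_{aj}\partial_{bj}^2-\partial_{aj}^2\partial_{bj}\big)F_s
$$
and an integral of fourth derivatives. By Lemmas \ref{main} and \ref{comp},
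\begin{equation}\label{exp}
\Big|L_{ab}q+\sum_j\varrho_j\Big|\preceq n\rho^4q,\qquad|\varrho_j|\preceq\rho^3q .
\end{equation}
In particular $|L_{ab}q|\preceq q$. If $\E\xi^3\ne0$, we need cancellation in the sum over $j$. We show that the $\varrho_j$ are almost orthogonal.

Fix two summation indices $j\ne l$. For $\iota=(\iota_1,\iota_2)\in\{\pm1\}^2$, consider the diagonal matrix with $\iota_1$ at place $j$, $\iota_2$ at place $l$, and ones elsewhere. Let $s^\iota$ be the conjugate of $s$ by this matrix. Put
$$
U_0(\iota)=q(s^\iota),\qquad U_1(\iota)=\rho^{-3}\iota_1\varrho_j(s^\iota),\qquad U_2(\iota)=\rho^{-3}\iota_2\varrho_l(s^\iota).
$$
In $F_s(\bH)$, conjugating $s$ is equivalent to conjugating $\bH$. The derivatives in $\varrho_j$ change sign with $\iota_1$ and not with $\iota_2$, and the reverse is true for $\varrho_l$. Consequently $U_i(\iota)$ is obtained from $U_i(1,1)$ by reflecting the off-diagonal entries of row $j$ if $\iota_1=-1$, and those of row $l$ if $\iota_2=-1$.

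We reflect these entries one at a time and use \eqref{diff}. Let $\mathsf d_1,\mathsf d_2$ denote differences in $\iota_1,\iota_2$, and put $\rho_1=n\rho^3=o(1)$. Then, for $i=0,1,2$,
\begin{equation}\label{par}
|U_i|\preceq q,\qquad|\mathsf d_1U_i|+|\mathsf d_2U_i|\preceq\rho_1q,\qquad|\mathsf d_1\mathsf d_2U_i|\preceq\rho_1^2q .
\end{equation}
In case (W) the two rows share the entry $\{j,l\}$. Its reflection is undone separately, at the cost $\rho^3q\le\rho_1^2q$.

Let $\mathcal G\subset\cS$ be the set on which the errors in all the $O(n^4)$ relations \eqref{exp} and \eqref{par} are at most $n^{-10}q$. On $\mathcal G$ these relations hold pointwise, with larger constants, and $\int_{\mathcal G^c}q\,ds\le Cn^{-70}$. For $s\in\mathcal G$ we have $U_0\ge q(s)/2$. So the product and quotient rules for differences give
$$
\Big|\sum_\iota\frac{\varrho_j\varrho_l}q(s^\iota)\Big|
=\rho^6\Big|\mathsf d_1\mathsf d_2\frac{U_1U_2}{U_0}\Big|\le C\rho^6\rho_1^2\,q(s).
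$$
We integrate this over the set of $s$ for which all four points $s^\iota$ lie in $\mathcal G$. This set and the measure $ds$ are invariant under the maps $s\mapsto s^\iota$. Since $q(s^\iota)\preceq q(s)$, the complement of the set has $q\,ds$-measure $O(n^{-70})$. Moreover $|\varrho_j\varrho_l|/q\le q$ on $\mathcal G$. Therefore
$$
\Big|\int_{\mathcal G}\frac{\varrho_j\varrho_l}q\,ds\Big|\le C\rho^6\rho_1^2,\qquad j\ne l .
$$
Together with \eqref{exp}, this yields
$$
\int_{\mathcal G}\frac{(L_{ab}q)^2}q\,ds\le C\big(n^2\rho^8+n\rho^6+n^2\rho^6\rho_1^2\big)\le Cn^{-2+12\eps}.
$$
Sum over $a,b$ and apply the Cauchy--Schwarz inequality, using $\int q\,ds\le1$. We obtain $\int_{\mathcal G}|\nabla q|\,ds\le Cn^{6\eps}$. The integral over $\mathcal G^c$ is $O(n^{-60})$, because $|L_{ab}q|\preceq q$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
Apply Corollary \ref{smooth} to the law $\mu$ of $S$ and the measures $\nu,\nu'$ of Section 4. By Lemma \ref{gap}, Lemma \ref{rough} and the choice of $t$, the first three terms are $O(n^{-1})$. By Lemma \ref{grad} the last term is $O(n^{-1/2+6\eps})$. Hence
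$$
\Delta_n(K)=\tfrac12\|\mu-\bar\mu\|\le Cn^{-\frac12+6\eps}.
$$
Since $\eps$ is arbitrarily small, both Theorems follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $\mathbf 1$ denote a vector of ones. Put $Q_k=\langle\mathbf 1,\bu_k\rangle\langle\mathbf 1,\bv_k\rangle$ in case (C), and $Q_k=\langle\mathbf 1,\bu_k\rangle^2-1$ in case (W). Then $\sum_{k\le p}\lambda_k^3Q_k$ is the sum of the entries of $\bH^3$ in the upper right block, or off the diagonal, respectively. Each of these entries has mean $n^{-3/2}\E\xi^3$. Hence
\begin{equation}\label{low}
\sum_{k=1}^p|\E\,\lambda_k^3Q_k|\ge c\sqrt n .
\end{equation}
The variable $Q_k^\circ$ formed from the Haar vectors is centered and independent of $\lambda_k$.

We use the isotropic delocalization theorems of \cite{BEKYY}. They apply to Wigner matrices, and to covariance matrices with $y$ bounded away from $0$ and $1$. They state that, for every fixed $\eps'>0$, the projection of $\bu_k$ or $\bv_k$ on a deterministic unit vector is at most $n^{-1/2+\eps'}$ with overwhelming probability. Thus $|\lambda_k^3Q_k|$ and $|\lambda_k^3Q_k^\circ|$ are at most $n^{\eps/2}$ with overwhelming probability. Truncating at this level, we get
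$$
|\E\,\lambda_k^3Q_k|\le2n^{\eps/2}\Delta_n(\{k\})+O(n^{-2}).
$$
Substitution into \eqref{low} proves the Theorem.
\end{proof}

\end{document}
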